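\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mst}{\mathfrak{M}}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\BPSs}{\mathcal{BPS}}
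\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\HO}{H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gl}{GL}
\DeclareMathOperator{\PGl}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\re}{Re}

\title[Cohomological DT theory over the integers]{Cohomological Donaldson--Thomas theory over the integers, and Gopakumar--Vafa lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cohomological integrality theorem with integer coefficients, for every quiver with potential and generic stability condition. The perverse cohomology of the relative Hall algebra is torsion-free and is freely generated by self-dual integral BPS sheaves, although the decomposition theorem fails in this setting. We deduce the PBW theorem for cohomological Hall algebras in positive characteristic, with a sharp bound on the prime. We also show that the integral Hall algebra of a symmetric quiver is a free divided power algebra. As applications, the Gopakumar--Vafa invariants of a flopping curve are the ranks of unimodular lattices which generate its Hall algebra, and the intersection cohomology of moduli spaces of vector bundles on a curve satisfies Poincar\'e duality over $\ZZ$. The main argument is microlocal. It uses neither weights nor the rational integrality theorem, which it reproves.
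\end{abstract}

\maketitle

\section{Introduction}

\subsection{Integral BPS sheaves}
Let $C$ be a flopping curve in a smooth threefold. Davison \cite{Dav19} showed that its Gopakumar--Vafa invariants $n_{C,r}$ are the dimensions of rational vector spaces, the BPS cohomology groups of the contraction algebra. For a $(0,-2)$-curve of width $d$ the only nonzero space is the vanishing cohomology of $t^{d+1}$. Singularity theory sees more here: a lattice with a unimodular Seifert form. For $r\geq 2$ there is no evident reason to expect such a structure. BPS cohomology is built from intersection complexes of singular varieties, and over $\ZZ$ these are usually not self-dual. Its meaning comes from the integrality theorem of Davison and Meinhardt \cite{DM20}, whose proof uses the decomposition theorem. We show that nevertheless the theory exists over $\ZZ$, in the generality of \cite{DM20}.

We work in either of the following settings.
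\begin{itemize}
\item[(Q)] Semistable complex representations, of a fixed slope, of a finite quiver $Q$ with potential $W$. The stability condition is \emph{generic}: the Euler form $\chi$ is symmetric on dimension vectors of this slope. For instance, $Q$ may be symmetric and the stability condition trivial.
\item[(C)] Semistable vector bundles, of a fixed slope, on a smooth projective curve of genus at least two. Here we put $W=0$.
\end{itemize}
Let $\Gamma$ be the monoid consisting of $0$ and the classes of the given slope. A class is a dimension vector in (Q) and a pair (rank, degree) in (C). For $\gamma\in\Gamma$ let $p\colon\Mst_\gamma\to\Msp_\gamma$ be the map from the smooth moduli stack to its coarse moduli space. Let $\phi_W=\bigoplus_{c\in\CC}\phi_{\Tr(W)-c}$ be the total vanishing cycle functor. For $\gamma\neq0$ let $\IC_\gamma$ be the intermediate extension of $\ZZ[\dim\Msp_\gamma]$ from the stable locus of $\Msp_\gamma$; it is zero if this locus is empty. We set
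\[
\cA_{W,\gamma}:=p_*\phi_W\ZZ_{\Mst_\gamma}[\dim\Mst_\gamma],\qquad \BPSs_{W,\gamma}:=\phi_W\IC_\gamma .
\]
The sum $\cA_W=\bigoplus_\gamma\cA_{W,\gamma}$ is an algebra for convolution along the direct sum map. Its hypercohomology is the cohomological Hall algebra of Kontsevich and Soibelman \cite{KS11}, with integer coefficients. We write $\pH(\cA_W)=\bigoplus_i\pH^i(\cA_W)[-i]$ for its total perverse cohomology. By $\Sym$ we mean the free graded-commutative algebra modulo torsion (see \S\ref{HallSec}), and $u$ is a variable of degree two.

\begin{thmx}\label{ThmA}
In either setting the following hold.
\begin{enumerate}
\item The perverse sheaves $\pH^i(\cA_{W,\gamma})$ are torsion-free. Hence their formation commutes with change of coefficients.
\item Each $\BPSs_{W,\gamma}$ is torsion-free and Verdier self-dual over $\ZZ$. For every field $K$, the complex $\IC_\gamma\otimes K$ is the intersection complex with coefficients in $K$.
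\item There is a canonical isomorphism of algebras
\[
\Sym\Big(\bigoplus_{\gamma\neq0}\BPSs_{W,\gamma}[-1]\otimes\ZZ[u]\Big)\xrightarrow{\ \sim\ }\pH(\cA_W).
\]
\end{enumerate}
\end{thmx}

No prime is inverted. One consequence is that the BPS Lie algebra is defined over $\ZZ$ (Proposition \ref{Lie}).

\subsection{PBW theorems}
Over $\QQ$ the complex $\cA_W$ is the sum of its perverse cohomology sheaves. Over $\ZZ$ it need not be, but only small primes interfere. Call a prime $\ell$ \emph{bad for $\gamma$} if $\gamma=\ell\alpha+\beta$ with $\alpha,\beta\in\Gamma$ and $\alpha\neq0$. A bad prime is at most $\max_i\gamma_i$ in (Q), and at most the greatest common divisor of the rank and the degree in (C).

\begin{thmx}\label{ThmB}
Let $R$ be obtained from $\ZZ$ by inverting the primes that are bad for $\gamma$. Then the Hall product induces an isomorphism in the derived category
\[
\Sym\Big(\bigoplus_{\alpha\neq0}\BPSs_{W,\alpha}[-1]\otimes\ZZ[u]\Big)_\gamma\otimes R\xrightarrow{\ \sim\ }\cA_{W,\gamma}\otimes R .
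\]
In particular, in (Q) the PBW theorem holds in degree $\gamma$ over every field of characteristic greater than $\max_i\gamma_i$.
\end{thmx}

The bound cannot be lowered (Example \ref{sharp}). When there is no potential we can also describe the absolute Hall algebra at the bad primes.

\begin{thmx}\label{ThmC}
Let $Q$ be a symmetric quiver with trivial stability condition. Then the Hall algebra $\bigoplus_\gamma\HO(\Mst_\gamma,\ZZ)$ is a free divided power superalgebra. That is, it has an ordered set of homogeneous elements $v$, of dimension vectors $\gamma_v$, such that the ordered monomials $\prod_v v^{n_v}/n_v!$, with $n_v\leq1$ whenever $\chi(\gamma_v,\gamma_v)$ is odd, form a $\ZZ$-basis.
\end{thmx}

Over $\QQ$ this was conjectured in \cite{KS11} and proved by Efimov \cite{Ef12}.

\subsection{Lattices}
For a finite-dimensional Jacobi algebra the sheaves in Theorem \ref{ThmA} are supported at points, so the theorem computes the integral Hall algebra itself. In particular, $n_{C,r}$ is the rank of a unimodular lattice, and the Hall algebra of the contraction algebra is an exterior algebra built from these lattices (Corollary \ref{flops}). In setting (C) we obtain integral Poincar\'e duality for the intersection cohomology of moduli of bundles, together with a bound on its torsion primes (Corollary \ref{curves}).

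\subsection{Morse groups}
Rational integrality theorems were proved by Meinhardt and Reineke \cite{MR19} for quivers, by Mozgovoy and Reineke \cite{MoRe15} for curves, and in \cite{DM20} for quivers with potential. They have since been extended to other reductive groups and to general symmetric stacks \cite{He24,BDIKP}. All these results have coefficients of characteristic zero.

We replace the decomposition theorem by the following observation. Near any point, $\Mst_\gamma$ looks like a stack of representations of a symmetric quiver. Such a quiver has a nondegenerate quadratic potential. The Jacobi algebra of this potential is semisimple, so its Hall algebra is made of the torsion-free groups $\HO(B\Gl_m,\ZZ)$. The vanishing cycle functors of these quadratic potentials are exact, and together they detect all the sheaves that concern us. So Theorem \ref{ThmA} can be tested on semisimple Jacobi algebras.

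The idea of controlling modular reduction by characteristic cycles is due to Vilonen and Williamson \cite{VW13}. The splitting of a sheaf whose characteristic variety is disconnected in codimension one goes back to Kashiwara and Kawai \cite{KaKa81}. Theorem \ref{ThmC} has a separate, algebraic proof. It adapts to $\ZZ$ the idea of Dotsenko and Mozgovoy \cite{DoMo21} that the dual of the Hall algebra is generated by the action of a Lie algebra.

\subsection{Plan of the paper}
Section \ref{background} fixes conventions. In Section \ref{Morse} we introduce Morse groups and compute them for the Hall algebra. Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC} are proved in Section \ref{main}. Section \ref{apps} contains the applications and a statement of what is left open.

\section{Hall algebras with integer coefficients}\label{background}

\subsection{Perverse sheaves and vanishing cycles}\label{pervSec}
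Complexes are bounded below, with constructible cohomology sheaves whose stalks are finitely generated. Functors and tensor products are derived. We use the usual middle perverse t-structure over $\ZZ$ \cite{BBD}, which on a point is the standard t-structure.

A perverse sheaf is \emph{torsion-free} if every prime $\ell$ acts injectively on it. By Nakayama's lemma, applied to stalks and costalks, a bounded complex $\cF$ is a torsion-free perverse sheaf if and only if $\cF\otimes\FF_\ell$ is perverse for all $\ell$. So torsion-free perverse sheaves are preserved by Verdier duality $\DD$, external products and finite direct images.

For a holomorphic function $f$ we put $\phi_f\cF=(R\Gamma_{\{\re f\geq0\}}\cF)|_{f^{-1}(0)}$. This functor is t-exact. It commutes with proper direct image, smooth inverse image and change of coefficients \cite{KaSc,Sch03}, and with $\DD$ \cite{Ma16}. The K\"unneth map gives the Thom--Sebastiani isomorphism \cite{Ma01,Sch03}
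\[
\phi_f\cF\boxtimes\phi_g\cG\xrightarrow{\ \sim\ }\phi_{f\boxplus g}(\cF\boxtimes\cG)|_{f^{-1}(0)\times g^{-1}(0)},
\]
which is therefore associative and symmetric.

\subsection{Singular supports}
Let $E$ be a complex manifold of dimension $n$, and let $\cF$ be a bounded complex on $E$. We use the following properties of the singular support $\SSu(\cF)\subset T^*E$.
\begin{itemize}
\item[(S1)] It is a closed conic Lagrangian analytic subset, and is empty only if $\cF=0$. Its complement is the largest open set $\Omega$ such that $\phi_f(\cF)_x=0$ whenever $f(x)=0$ and $df_x\in\Omega$. Also $\SSu(\cF\boxtimes\cG)\subset\SSu(\cF)\times\SSu(\cG)$. See \cite[8.5.5, 8.6.4, 5.4.1]{KaSc}.
\item[(S2)] Let $f(x)=0$. Suppose that near $df_x$ the set $\SSu(\cF)$ is the conormal bundle $T^*_SE$ of a submanifold, and that $f|_S$ has a nondegenerate critical point at $x$. Then $\phi_f(\cF)_x\neq0$. See \cite[6.6.1, 7.5.3]{KaSc}.
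\item[(S3)] Let $\cF,\cG$ be perverse sheaves over a field. Then $\mu hom(\cF,\cG)[n]$ is a perverse sheaf on $T^*E$ supported on $\SSu(\cF)\cap\SSu(\cG)$, and the direct image of $\mu hom(\cF,\cG)$ on $E$ is $\RHom(\cF,\cG)$. See \cite[10.3.20, 5.4.10, 4.4.2]{KaSc}.
\end{itemize}

\begin{lemma}\label{ExtLemma}
Let $\cF,\cG$ be torsion-free perverse sheaves with $\dim(\SSu(\cF)\cap\SSu(\cG))\leq n-2$. Then $\RHom(\cF,\cG)$ is concentrated in degrees at least two.
\end{lemma}
\begin{proof}
Reduction modulo $\ell$ does not enlarge singular supports. A perverse sheaf with support of dimension at most $n-2$ lies in degrees at least $2-n$. So by (S3), $\RHom(\cF,\cG)\otimes\FF_\ell$ lies in degrees at least two, for every $\ell$. The stalks of $\RHom(\cF,\cG)$ are finitely generated, and the claim follows.
\end{proof}

\subsection{Local models}\label{localSec}
A point $x\in\Msp_\gamma$ is a polystable object $\bigoplus_iS_i\otimes V_i$, with the $S_i$ stable and distinct. Put $m_i=\dim V_i$, and call $\sum_im_i$ the \emph{length} of $x$. The direct sum maps $\oplus\colon\Msp_\alpha\times\Msp_\beta\to\Msp_{\alpha+\beta}$ are finite, by \cite[Lem.2.1]{MR19} in (Q) and by projectivity in (C). So the points of length at least $k$ form a closed set. Set
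\[
H=\Aut(x)=\prod_i\Gl(V_i),\qquad N=\Ext^1(x,x)=\bigoplus_{i,j}\Hom(V_i,V_j)^{\oplus a_{ij}} .
\]
The numbers $a_{ij}=\delta_{ij}-\chi(S_i,S_j)$ are symmetric in $i,j$. We write $N=N^H\oplus N'$, where
\begin{equation}\label{Nprime}
N'=\bigoplus_i\mathfrak{sl}(V_i)^{\oplus a_{ii}}\oplus\bigoplus_{i<j}\big(\Hom(V_i,V_j)\oplus\Hom(V_j,V_i)\big)^{\oplus a_{ij}} .
\end{equation}

By Luna's slice theorem \cite{Lu73}, \'etale locally at $x$ the map $p$ is isomorphic to $N/H\to N/\!/H$, with $x$ corresponding to $0$. We fix such a \emph{local model} for each $x$, and use it over small analytic neighbourhoods. The conjugacy class of the stabiliser defines a finite stratification of $\Msp_\gamma$. We take the strata to be connected. In the local model, the stratum through $x$ is $N^H$.

We need two further facts about the local model. First, if $x'$ is close to $x$, then the closed orbit over $x'$ contains a point close to $0\in N$. Indeed, the vectors of minimal norm in closed orbits form a closed cone that meets the null cone only at $0$ \cite{KN79}, so this cone is proper over $N/\!/H$.

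Second, $p$ is approximated by proper maps, as in \cite[Sec.4.1]{DM20}. The variety of representations with $r$ generating vectors is projective over $N/\!/H$. It is open in a vector bundle over $N/H$, and the fibrewise codimension of its complement tends to infinity with $r$. So in any given range of degrees, and with any coefficients, it computes $p_*$ once $r$ is large. It follows that $p_*$ commutes with vanishing cycles. Writing $\cA$ for the algebra $\cA_W$ with $W=0$, we get $\cA_W\cong\phi_W\cA$.

\subsection{The Hall product}\label{HallSec}
For complexes on $\coprod_\gamma\Msp_\gamma$ put $\cF\boxdot\cG=\oplus_*(\cF\boxtimes\cG)$. This product is symmetric. As in \cite{DM20}, in degrees $\alpha,\beta\in\Gamma$ we multiply the usual symmetry by $(-1)^{\chi(\alpha,\beta)+\chi(\alpha,\alpha)\chi(\beta,\beta)}$. Since $\dim\Mst_\alpha=-\chi(\alpha,\alpha)$, the resulting symmetry on $\cA_\alpha\boxdot\cA_\beta$ is $(-1)^{\chi(\alpha,\beta)}$ times the map that exchanges the factors of $\Mst_\alpha\times\Mst_\beta$.

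Let $\cF$ be a sum of shifts of torsion-free perverse sheaves. We define $\Sym^k(\cF)$ to be the image of $\sum_{\sigma\in\mathfrak S_k}\sigma$ acting on $\cF^{\boxdot k}$, and regard it as a quotient of $\cF^{\boxdot k}$. It is the largest torsion-free quotient of the coinvariants. The sum $\Sym(\cF)=\bigoplus_k\Sym^k(\cF)$ is a quotient of the tensor algebra. The functor $\phi_W$ is exact, and it is symmetric monoidal by Thom--Sebastiani. Hence
\begin{equation}\label{phiSym}
\phi_W\Sym(\cF)\cong\Sym(\phi_W\cF).
\end{equation}

Let $\gamma=\alpha_1+\dots+\alpha_k$, and let $\Mst_{\alpha_1,\ldots,\alpha_k}$ be the stack of filtered objects with semistable graded pieces of these classes. The iterated product $\cA_{\alpha_1}\boxdot\dots\boxdot\cA_{\alpha_k}\to\cA_\gamma$ is given by pullback and proper pushforward along
\[
\textstyle\prod_j\Mst_{\alpha_j}\longleftarrow\Mst_{\alpha_1,\ldots,\alpha_k}\longrightarrow\Mst_\gamma .
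\]
The product on $\cA_W$ is obtained by applying $\phi_W$.

The left and middle stacks are open and closed in the stacks of maps from $B\Gm$ and from $\mathbb A^1/\Gm$ to $\Mst_\gamma$. Their formation commutes with base change on $\Msp_\gamma$, so they can be computed in the local model \cite[Sec.1]{HL14}. Near $x$, the diagram is the disjoint union, over ordered decompositions $x\cong x_1\oplus\dots\oplus x_k$ with $x_j\in\Msp_{\alpha_j}$, of the diagrams
\begin{equation}\label{localHall}
N_0/L\longleftarrow(N_0\oplus N_+)/P\longrightarrow N/H .
\end{equation}
Here the decomposition defines a cocharacter of $H$, with Levi subgroup $L=\prod_j\Aut(x_j)$ and parabolic subgroup $P$, and $N=N_-\oplus N_0\oplus N_+$ according to the sign of the weights. Note that $N_0=\bigoplus_j\Ext^1(x_j,x_j)$.

\section{Morse groups}\label{Morse}

\subsection{Conormal geometry}
Embed a small open subset of $\Msp_\gamma$ as a closed subspace of an open set $E\subset\CC^n$. We identify covectors with linear functions. Let $\Lambda\subset T^*E$ be the set of pairs $(x,\xi)$ such that $\xi\circ p$ has a critical point over $x$. The critical locus is closed and invariant. So in the local model the condition says that $0\in N$ is critical, or equivalently that $\xi$ annihilates $N^H$. Thus
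\[
\Lambda=\coprod_ST^*_SE,
\]
where $S$ runs over the strata. This set is closed, by the first fact in \S\ref{localSec}. Let $\Lambda^{\mathrm{st}}\subset\Lambda$ be the closure of the conormal bundle of the stable locus.

For $(x,\xi)\in\Lambda$ let $h_\xi$ be the Hessian at $0$ of $(\xi\circ p)|_{N'}$. The map $p|_{N'}$ has zero differential at $0$, so any function with differential $\xi$ at $x$ gives the same form. Every invariant quadratic form on $N'$ is a function on $N/\!/H$, and so is of the form $h_\xi$. Thus $\xi\mapsto h_\xi$ is a linear surjection from the conormal space at $x$ onto the space of invariant quadratic forms on $N'$.

\begin{lemma}\label{conormal}
Let $S$ be a stratum.
\begin{enumerate}
\item If $(x,\xi)\in T^*_SE$ and $h_\xi$ is nondegenerate, then $\Lambda=T^*_SE$ near $(x,\xi)$.
\item If the points of $S$ have length at least three, then $\Lambda^{\mathrm{st}}\cap T_S^*E$ has dimension at most $n-2$.
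\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=\ker h_\xi$, and let $s$ be the least dimension of the stabiliser in $H$ of a vector of $K$. We claim that $\dim\Aut(x')\geq s$ for all $(x',\xi')\in\Lambda$ close to $(x,\xi)$.

Write $N=N^H\oplus K\oplus N''$ with $N''\subset N'$ invariant. Choose a point $y$ close to $0$ in the closed orbit over $x'$. It is a critical point of the invariant function $\xi'\circ p$, and by continuity the Hessian at $y$ is nondegenerate on $N''$. Suppose that $X\in\operatorname{Lie}(H)$ kills the $K$-component of $y$. Then $Xy\in N''$. By invariance, $Xy$ lies in the radical of the Hessian. So $Xy=0$, which proves the claim.

If $K=0$, the claim shows that $y\in N^H$, that is, $x'\in S$. This is (1).

For (2), by \eqref{Nprime} an invariant form on $N'$ consists of a symmetric matrix of size $a_{ii}$ for each $i$ with $m_i\geq2$, and a square matrix of size $a_{ij}$ for each $i<j$. Outside a subset of codimension two, the coranks of these matrices sum to at most one. Then $K$ is one of
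\[
0,\qquad\mathfrak{sl}(V_i),\qquad\Hom(V_i,V_j)\oplus\Hom(V_j,V_i).
\]
Stable objects have one-dimensional automorphism groups, so it suffices to show that $s\geq2$ in each case.

In the first two cases $s$ is at least the rank of $H$, which is the length of $x$. In the third case $s\geq 2$ is clear if $x$ has a stable summand other than $S_i$ and $S_j$. So assume that $m_i+m_j\geq3$. View $(a,b)\in K$ as a representation of the oriented 2-cycle. It has the endomorphism $(ba,ab)$, and we are done unless this is a scalar. If the scalar is nonzero, then $m_i=m_j\geq2$ and the stabiliser is $\Gl_{m_i}$. If it is zero, the representation is a sum of representations of dimension at most two, and so is decomposable.
\end{proof}

\subsection{Adapted sheaves}
\begin{definition}
A complex $\cF$ on $\Msp_\gamma$ is \emph{adapted} if $\phi_f\cF$ is supported in $p(\crit(f\circ p))$ for every locally defined holomorphic function $f$.
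\end{definition}
Since $\phi_f$ is t-exact, all subquotients of the perverse cohomology sheaves of an adapted complex are adapted. The complex $\cA_\gamma$ is adapted, because $p_*$ commutes with $\phi_f$. The same holds for $\cA_{\alpha_1}\boxdot\dots\boxdot\cA_{\alpha_k}$. Indeed, $N_0$ is the fixed locus of a cocharacter, so a critical point of $(f\circ p)|_{N_0}$ is a critical point of $f\circ p$.

For each $x$ fix a nondegenerate $H$-invariant quadratic form $q$ on $N$. One exists by \eqref{Nprime}. We regard $q$ also as a function on $\Msp_\gamma$ near $x$, and define the \emph{Morse group}
\[
\mu_x(\cF):=\HO(\phi_q(\cF)_x).
\]
If $\cF$ is adapted then $\phi_q\cF$ is supported at $x$. Hence $\mu_x$ is an exact functor from adapted perverse sheaves to abelian groups. Moreover $\mu_x(\pH^i(\cF))$ is the degree $i$ part of $\mu_x(\cF)$.

\begin{proposition}\label{detect}
Let $\cF$ be an adapted perverse sheaf. Every irreducible component of $\SSu(\cF)$ is the closure of $T_S^*E$, for a stratum $S$ such that $\mu_x(\cF)\neq0$ for all $x\in S$. In particular:
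\begin{enumerate}
\item if all Morse groups of $\cF$ vanish, then $\cF=0$;
\item if all Morse groups of $\cF$ are torsion-free, then so is $\cF$.
\end{enumerate}
\end{proposition}
Here strata are intersected with the chart $E$ and divided into connected components.
\begin{proof}
By (S1), $\SSu(\cF)$ is a Lagrangian subset of the closed set $\Lambda$. So its components are closures of conormal bundles of strata. Let $S$ be such a stratum and let $x\in S$. The summands $N^H$ and $N'$ are orthogonal for $q$, so $q$ is nondegenerate on each. Extend $q$ to $E$. Lemma \ref{conormal}(1) gives $\SSu(\cF)=T^*_SE$ near $dq_x$, and then $\mu_x(\cF)\neq0$ by (S2). This implies (1). For (2), apply (1) to the kernel of multiplication by $\ell$.
\end{proof}

\subsection{The Morse groups of the Hall algebra}
For a group $G\subset H$ and a $G$-invariant subvariety $Y\subset N$, write
\[
\HO_G(Y,q):=\HO_G(Y,Y\cap\{\re q<0\};\ZZ).
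\]
The local model is invariant under scaling by positive real numbers, so stalks at $0$ are given by global sections. Thus $\mu_x(\cA_\gamma)=\HO_H(N,q)[\dim N-\dim H]$. In the same way, $\mu_x(\cA_{\alpha_1}\boxdot\dots\boxdot\cA_{\alpha_k})$ is the sum, over the decompositions of $x$, of shifts of the groups $\HO_L(N_0,q)$.

Since $q$ is nondegenerate, the nonequivariant group $\HO(N,q)$ is $\ZZ$, placed in degree $\dim N$. An isometry of $q$ acts on it by its determinant. As $H$ is connected, the Thom isomorphism gives
\begin{equation}\label{MorseA}
\mu_x(\pH^i(\cA_\gamma))\cong\HO^{i-\dim H}(BH,\ZZ).
\end{equation}
Likewise $\HO_L(N_0,q)$ is free of rank one over $\HO(BL,\ZZ)$.

\begin{lemma}\label{product}
On the summand indexed by a decomposition of $x$, the Hall product is, up to sign, the pushforward $\HO(BL,\ZZ)=\HO(BP,\ZZ)\to\HO(BH,\ZZ)$. In particular it is surjective.
\end{lemma}
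\begin{proof}
By \eqref{localHall} the map is the composite
\begin{equation}\label{composite}
\HO_L(N_0,q)\cong\HO_L(N_0\oplus N_+,q)\xrightarrow{\ \iota_+\ }\HO_L(N,q)=\HO_P(N,q)\xrightarrow{\ \pi_+\ }\HO_H(N,q).
\end{equation}
Here $\iota_+$ is the Gysin map and $\pi_+$ is integration over the fibre $H/P$. We have $q=q|_{N_0}+\langle n_-,n_+\rangle$ for a perfect pairing between $N_-$ and $N_+$. When $n_-\neq0$, this is a nonconstant affine function of $n_+$. So $\{n_-\neq0,\ \re q<0\}$ is a bundle of half-spaces, and its inclusion into $\{n_-\neq0\}$ is a homotopy equivalence. Thus $\HO_L(\{n_-\neq0\},q)=0$, and $\iota_+$ is an isomorphism of $\HO(BL,\ZZ)$-modules.

The projection formula identifies $\pi_+$ with the stated pushforward. It is surjective because $H$ is a product of general linear groups: the class of a point of $H/P$ is an integral polynomial in the tautological Chern classes.
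\end{proof}

\begin{proposition}\label{comm}
For $\gamma\neq0$ the sheaves $\pH^i(\cA_\gamma)$ are torsion-free, and they vanish for $i\leq0$. The Hall product makes $\pH(\cA)$ a commutative algebra.
\end{proposition}
\begin{proof}
The first assertion follows from \eqref{MorseA} and Proposition \ref{detect}. It gives $\pH(\cA\boxdot\cA)=\pH(\cA)\boxdot\pH(\cA)$, so $\pH(\cA)$ is an algebra.

By Proposition \ref{detect}, applied to the image of the commutator, commutativity can be checked on Morse groups. Let $x=x_1\oplus x_2$, with summands of classes $\alpha,\beta$. The opposite product is given by \eqref{composite} for the inverse cocharacter, with maps $\iota_-$ and $\pi_-$. The subspaces $N_+$ and $N_-$ are exchanged by a product of $\dim N_+$ reflections fixing $N_0$. The sign relating $\iota_+$ and $\iota_-$ can be computed nonequivariantly, so $\iota_-=(-1)^{\dim N_+}\iota_+$. The localisation formula gives $\pi_-=(-1)^{\dim H/P}\pi_+$. Finally $\dim H/P-\dim N_+=\chi(\alpha,\beta)$. So the two products differ by exactly the sign built into the symmetry in \S\ref{HallSec}.
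\end{proof}

\section{Integrality}\label{main}

\subsection{The generators}
For $\gamma\neq0$ let $\cD^i_\gamma\subset\pH^i(\cA_\gamma)$ be the image of all products of two factors with nonzero classes. Let $\cP^i_\gamma$ be the quotient.

\begin{proposition}\label{IC}
We have $\cP^i_\gamma\cong\IC_\gamma$ canonically if $i$ is odd and positive, and $\cP_\gamma^i=0$ otherwise. The sheaf $\IC_\gamma$ is torsion-free and self-dual, and its singular support is $\Lambda^{\mathrm{st}}$. For every field $K$, the complex $\IC_\gamma\otimes K$ is the intersection complex with coefficients in $K$.
\end{proposition}
\begin{proof}
Over the stable locus $\cD^i_\gamma$ vanishes, $p$ is a $\Gm$-gerbe, and $\dim\Msp_\gamma=\dim\Mst_\gamma+1$. So there $\cP^i_\gamma$ is the constant perverse sheaf with fibre $\HO^{i-1}(B\Gm,\ZZ)$. At every other point $\mu_x(\cP^i_\gamma)=0$, by Lemma \ref{product}. Proposition \ref{detect} shows that $\cP^i_\gamma$ is torsion-free and that $\SSu(\cP^i_\gamma)\subset\Lambda^{\mathrm{st}}$.

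A subobject or quotient of $\cP^i_\gamma$ that is supported off the stable locus has no nonzero Morse group, and so vanishes. Thus $\cP^i_\gamma$ is the intermediate extension of its restriction to the stable locus. The complexes $\DD\cP^i_\gamma$ and $\cP^i_\gamma\otimes K$ are again perverse and adapted, and their Morse groups vanish off the stable locus. So they too are intermediate extensions.
\end{proof}

Over $\QQ$ one lifts $\cP^{2j+1}_\gamma$ to $\pH^{2j+1}(\cA_\gamma)$ by multiplying $\pH^1(\cA_\gamma)$ by the $j$th power of a tautological class. Over $\ZZ$ this needs a class restricting to a generator of $\HO^2(B\Gm,\ZZ)$, and for divisible $\gamma$ there may be none. A lift exists all the same.

\begin{proposition}\label{split}
The surjection $\pH^i(\cA_\gamma)\to\cP^i_\gamma$ has a unique section.
\end{proposition}
\begin{proof}
We may assume that $i$ is odd. The number $\dim H=\sum_jm_j^2$ has the same parity as the length of $x$. So by \eqref{MorseA}, the Morse groups of $\cD^i_\gamma$ vanish at points of length two. They also vanish at stable points. By Proposition \ref{detect}, $\SSu(\cD^i_\gamma)$ lies over the closed set of points of length at least three. By Lemma \ref{conormal}(2), it meets $\SSu(\cP^i_\gamma)=\Lambda^{\mathrm{st}}$ in dimension at most $n-2$.

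Both sheaves are torsion-free, so Lemma \ref{ExtLemma} applies in every chart. Taking hypercohomology gives $\Hom(\cP^i_\gamma,\cD^i_\gamma)=\Ext^1(\cP^i_\gamma,\cD^i_\gamma)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmA}}
We have $\cA_W=\phi_W\cA$. By \S\ref{pervSec} and \eqref{phiSym}, it is enough to treat the case $W=0$. Parts (1) and (2) are then Propositions \ref{comm} and \ref{IC}.

For (3), Propositions \ref{IC} and \ref{split} make
\[
\cP:=\bigoplus_{\gamma\neq0}\IC_\gamma[-1]\otimes\ZZ[u]
\]
a canonical direct summand of $\pH(\cA)$. The algebra $\pH(\cA)$ is commutative and torsion-free, so we obtain a homomorphism $\Sym(\cP)\to\pH(\cA)$. Its source and target are adapted. By Proposition \ref{detect} it suffices to show that it induces an isomorphism on each Morse group. Fix $x$, of length $k\geq1$. For every $j$ we have
\[
\mu_x(\cP^{\boxdot j})=\bigoplus_{x\cong x_1\oplus\dots\oplus x_j}\HO\big(\phi_{q\circ\oplus}(\cP^{\boxtimes j})_{(x_1,\ldots,x_j)}\big),
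\]
where all the $x_t$ are nonzero.

We first show that a summand vanishes unless every $x_t$ is stable. Embed each factor in a chart, extend $q\circ\oplus$ to the product of the charts, and let $(\xi_1,\ldots,\xi_j)$ be its differential. The pullback of $q\circ\oplus$ to the product of the stacks has Hessian $q|_{N_0}$, which is nondegenerate. This Hessian is invariant under $\prod_t\Aut(x_t)$, so each $h_{\xi_t}$ is an orthogonal summand of it, and is nondegenerate. If $x_t$ is not stable, Lemma \ref{conormal}(1) gives $(x_t,\xi_t)\notin\Lambda^{\mathrm{st}}$. The summand then vanishes by (S1) and Proposition \ref{IC}.

So only $j=k$ contributes, and the summands are indexed by the orderings of the stable factors of $x$. The group $\mathfrak S_k$ permutes the orderings transitively, with stabiliser the Weyl group $\mathfrak W=\prod_i\mathfrak S_{m_i}$ of $H$. For a given ordering, $L$ is a maximal torus. Since $\cP=\pH(\cA)$ on the stable loci, the corresponding summand is
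\[
\HO_L(N_0,q)\cong\ZZ[u_1,\ldots,u_k].
\]
This is a free graded module of rank one over $\HO(BL,\ZZ)$, on which $\mathfrak W$ acts semilinearly. So $\mathfrak W$ acts by permuting the variables, twisted by a character $\epsilon\colon\mathfrak W\to\{\pm1\}$. By Lemma \ref{product}, the product is the surjection
\begin{equation}\label{antisym}
\ZZ[u_1,\ldots,u_k]\longrightarrow\ZZ[u_1,\ldots,u_k]^{\mathfrak W},\qquad g\longmapsto\pm\Delta^{-1}\sum_{w\in\mathfrak W}\operatorname{sgn}(w)\,w(g),
\end{equation}
where $\Delta$ is the product of the positive roots of $H$. By commutativity this map is invariant for the twisted action, which forces $\epsilon=\operatorname{sgn}$.

The functor $\mu_x$ is exact. So $\mu_x(\Sym^k(\cP))$ is the quotient of $\ZZ[u_1,\ldots,u_k]$ by the kernel of $\sum_w\operatorname{sgn}(w)w$. This is also the kernel of \eqref{antisym}, and the proof is complete. \qed

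\subsection{The BPS Lie ring}
\begin{proposition}\label{Lie}
The commutator of $\cA_W$ lifts uniquely to a bracket on $\bigoplus_{\gamma\neq0}\BPSs_{W,\gamma}[-1]$. This bracket is antisymmetric and satisfies the Jacobi identity. It therefore makes BPS cohomology with integer coefficients a Lie ring, for the sign rule of \S\ref{HallSec}.
\end{proposition}
\begin{proof}
Omit the degree $\gamma=0$, and put $\mathcal B={}^p\tau_{\leq1}\cA_W=\bigoplus_\gamma\BPSs_{W,\gamma}[-1]$ and $\mathcal C={}^p\tau_{\geq2}\cA_W$. The object $\mathcal B^{\boxdot2}$ lies in perverse degree two. Its commutator map to $\mathcal C$ vanishes, as $\pH(\cA_W)$ is commutative. So the commutator lifts to $\mathcal B$. The lift is unique, and hence antisymmetric, because $\Hom(\mathcal B^{\boxdot2},\mathcal C[-1])=0$.

For the Jacobi identity we may take $W=0$ and then apply $\phi_W$. The identity holds in $\cA$. So it suffices to prove the vanishing of
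\[
\Hom(\mathcal B^{\boxdot3},\mathcal C[-1])=\Hom(\mathcal B^{\boxdot3}[3],\pH^2(\cA)).
\]
The image of such a map is supported at points of length at least three. There the Morse groups of $\pH^2(\cA)$ vanish, by \eqref{MorseA}. So the image is zero.
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}
Again we may assume that $W=0$. Let $\alpha\neq0$ be a class with $\gamma-\alpha\in\Gamma$, and let $d$ be the greatest common divisor of its coordinates. Some line bundle on $\Mst_\alpha$ has weight $d$ for the scalar automorphisms. In (Q) we combine the determinants at the vertices. In (C) we combine the determinant at a point with the determinant of cohomology. Every prime dividing $d$ is bad, so we obtain a class $u_\alpha\in\HO^2(\Mst_\alpha,R)$ restricting to the generator of $\HO^2(B\Gm,R)$. Consider the maps
\[
\IC_\alpha[-1-2j]\otimes R\longrightarrow\cA_\alpha[-2j]\otimes R\xrightarrow{\ u_\alpha^j\ }\cA_\alpha\otimes R .
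\]
On perverse cohomology they agree with the sections of Proposition \ref{split} over the stable locus. They therefore agree everywhere, as $\IC_\alpha$ has no nonzero quotient supported off this locus. We have thus lifted the inclusion $\cP_\alpha\otimes R\to\pH(\cA_\alpha)\otimes R$ to the derived category.

Order the classes $\alpha$. Suppose that $\gamma=\sum_\alpha k_\alpha\alpha$. Every prime $\ell\leq k_\alpha$ is bad, so over $R$ the symmetrising idempotent splits $\Sym^{k_\alpha}(\cP_\alpha)$ off from $\cP_\alpha^{\boxdot k_\alpha}$. Ordered Hall products now give a morphism $\Sym(\cP)_\gamma\otimes R\to\cA_\gamma\otimes R$. On perverse cohomology it is the isomorphism of Theorem \ref{ThmA}, so it is an isomorphism. \qed

\begin{example}\label{sharp}
Let $Q$ have one vertex and $g\geq4$ loops, let $W=0$, and let $\gamma=\ell$ be a prime. The non-simple representations have codimension at least three in the space of $g$-tuples of matrices, and at least five in the cone $\Msp_\ell$. Hence
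\[
\IH^3(\Msp_\ell,\ZZ)\cong\HO^3(\Msp_\ell^{\mathrm{st}},\ZZ)\cong\HO^3(B\PGl_\ell,\ZZ)\cong\ZZ/\ell .
\]
On the other hand $\HO(\Mst_\ell,\ZZ)=\HO(B\Gl_\ell,\ZZ)$ is torsion-free. So $\IC_\ell[-1]$ is not a direct summand of $\cA_\ell$ unless $\ell$ is inverted. Thus the bound in Theorem \ref{ThmB} is sharp, and perverse cohomology cannot be omitted from Theorem \ref{ThmA}.
\end{example}

\subsection{Proof of Theorem \ref{ThmC}}
Write $\mathcal H$ for the algebra, and $e_i$ for the dimension vector of the simple representation at a vertex $i$. Then $\mathcal H_\gamma$ is the group of integral polynomials in variables $x_{i,1},\ldots,x_{i,\gamma_i}$ that are symmetric for each $i$. By \cite[Sec.2]{KS11}, the product of $F\in\mathcal H_\alpha$ and $G\in\mathcal H_\beta$ is
\[
F*G=\sum F(x')G(x'')\prod_{i,a,j,b}(x''_{j,b}-x'_{i,a})^{-\chi(e_i,e_j)},
\]
summed over the ways of dividing the variables into sets $x',x''$ of sizes $\alpha,\beta$. The algebra is graded by $\gamma$ and by cohomological degree, and each piece is free of finite rank.

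A \emph{derivation of weight} $\delta\neq0$ is a homogeneous operator $D$ on $\mathcal H$ that lowers dimension vectors by $\delta$ and satisfies
\[
D(F*G)=DF*G+(-1)^{\chi(\delta,\alpha)}F*DG .
\]
If $D,D'$ are derivations of weights $\delta,\delta'$, then so is $DD'-(-1)^{\chi(\delta,\delta')}D'D$. Call $D$ \emph{odd} if $\chi(\delta,\delta)$ is odd. In that case $D^2$ is a derivation. Let $\varepsilon\colon\mathcal H\to\mathcal H_0=\ZZ$ be the projection.

For $F\in\mathcal H_\gamma$, call one of the variables at the vertex $i$ by the name $z$, and the remaining variables $x$. Let $\partial_{i,k}F\in\mathcal H_{\gamma-e_i}$ be the coefficient of $z^k$ in the expansion at $z=\infty$ of
\[
F(x,z)\prod_{j,b}(x_{j,b}-z)^{\chi(e_i,e_j)} .
\]
Splitting the sum for $F*G$ according to whether $z$ lies in $x'$ or in $x''$ shows that $\partial_{i,k}$ is a derivation of weight $e_i$. The series multiplying $F$ is invertible over $\ZZ$. So if $\gamma\neq0$ and $F$ is nonzero modulo a prime, then so is some $\partial_{i,k}F$. By induction on $\gamma$, the functionals $\varepsilon D_1\cdots D_k$, with the $D_j$ derivations, separate elements modulo every prime. They therefore span the graded dual $\mathcal H^\vee$ over $\ZZ$.

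Choose an ordered set of derivations $D_v$ such that the $\varepsilon D_v$ form a basis of the subgroup of $\mathcal H^\vee$ spanned by all $\varepsilon D$. Consider a word $\varepsilon D_1\cdots D_k$ modulo shorter words. Its factors can be permuted, up to sign. A factor $D$ with $\varepsilon D=0$ can be moved to the front, where it kills the word. So each factor can be replaced by an integral combination of the $D_v$. A repeated odd factor shortens the word. By induction on $k$, the group $\mathcal H^\vee$ is spanned by the ordered monomials
\[
f_I=\varepsilon\prod_vD_v^{I_v},\qquad I_v\leq1\text{ if $D_v$ is odd}.
\]
The Leibniz rule gives
\begin{equation}\label{Leibniz}
f_I(F*G)=\sum_{J+J'=I}\pm\prod_v\binom{I_v}{J_v}\,f_J(F)f_{J'}(G).
\end{equation}

The $f_I$ with $|I|\leq1$ are linearly independent by construction. Suppose that those with $|I|<k$ are independent, where $k\geq 2$, and that $\sum_{|I|\leq k}c_If_I=0$. Evaluate this on $F*G$ with $\alpha,\beta\neq0$, and use \eqref{Leibniz}. The terms with $|J|=1$ and $|J'|=k-1$ give $I_vc_I=0$ for all $v$ whenever $|I|=k$. So these $c_I$ vanish, and then all do. Hence the $f_I$ form a basis of $\mathcal H^\vee$.

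By \eqref{Leibniz} the dual basis $f^I$ of $\mathcal H$ satisfies $f^J*f^{J'}=\pm\prod_v\binom{J_v+J'_v}{J_v}f^{J+J'}$, where the right-hand side is zero if an odd index is repeated. So, up to sign, the $f^I$ are the divided monomials in the elements dual to the $\varepsilon D_v$. \qed

\section{Lattices from Jacobi algebras and from curves}\label{apps}

\subsection{Finite-dimensional Jacobi algebras and flopping curves}
Let $A=\CC\{Q,W\}$ be a finite-dimensional analytic Jacobi algebra, with $Q$ symmetric. Let $0_\gamma\in\Msp_\gamma$ be the point given by the nilpotent representations. By \cite[Sec.2.4, 2.5]{Dav19}, the function $\Tr(W)$ converges near $0_\gamma$, and $0_\gamma$ is isolated in the image of its critical locus. Define
\[
\BPS^{\ZZ}_{A,\gamma}:=\HO\big(\phi_{\Tr(W)}(\IC_\gamma)_{0_\gamma}\big),\qquad
\mathcal H_A:=\bigoplus_\gamma\HO\big(\phi_{\Tr(W)}(\cA_\gamma)_{0_\gamma}\big).
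\]
Thus $\mathcal H_A$ is the integral cohomological Hall algebra of $A$. The rationalisation of $\BPS^\ZZ_{A,\gamma}$ is the BPS cohomology of \cite{Dav19}, whose dimension is the BPS invariant $\omega_{A,\gamma}$.

\begin{corollary}\label{flops}
The group $\BPS^\ZZ_{A,\gamma}$ lies in degree zero, is free of rank $\omega_{A,\gamma}$, and carries a unimodular bilinear form. For the sign rule of \S\ref{HallSec}, $\mathcal H_A$ is the exterior algebra over $\ZZ$ on $\bigoplus_{\gamma\neq0}\BPS^\ZZ_{A,\gamma}[-1]\otimes\ZZ[u]$.

In particular, if $A$ is the contraction algebra of a flopping curve $C$, then $\BPS^\ZZ_{A,r}$ is a unimodular lattice of rank $n_{C,r}$.
\end{corollary}
\begin{proof}
For an adapted perverse sheaf $\cF$, the sheaf $\phi_{\Tr(W)}\cF$ is supported at $0_\gamma$ in a neighbourhood of that point. So on such sheaves the functor $\cF\mapsto\phi_{\Tr(W)}(\cF)_{0_\gamma}$ is exact and commutes with duality. It is symmetric monoidal, since $(0_\alpha,0_\beta)$ is the only preimage of $0_{\alpha+\beta}$ under $\oplus$. Apply this functor to Theorem \ref{ThmA} for the zero potential. On a point, a torsion-free self-dual perverse sheaf is a free abelian group with a unimodular form, and $\Sym$ of a free group in odd degrees is its exterior algebra. Finally, $\omega_{A,r}=n_{C,r}$ for contraction algebras by \cite[Thm.A]{Dav19}.
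\end{proof}

Like the Seifert form of a singularity, this form need not be symmetric.

\subsection{Intersection cohomology}
\begin{corollary}\label{curves}
Let $\Msp$ be the moduli space of semistable bundles of rank $r$ and degree $d$ on a smooth projective curve of genus at least two. Then $\IH(\Msp,\ZZ)$ satisfies Poincar\'e duality over $\ZZ$. In particular its intersection form is unimodular modulo torsion. It has no $\ell$-torsion for any prime $\ell>\gcd(r,d)$.
\end{corollary}
\begin{proof}
The variety $\Msp$ is projective, so duality follows from Theorem \ref{ThmA}(2). After inverting the primes $\ell\leq\gcd(r,d)$, Theorem \ref{ThmB} makes $\IH(\Msp,\ZZ)$ a direct summand of the integral cohomology of the stack of semistable bundles. The latter is torsion-free, by Atiyah and Bott \cite{AB83}.
\end{proof}

\subsection{What is left open}
On a projective Calabi--Yau threefold, moduli stacks of semistable sheaves are locally critical loci of analytic potentials \cite{To18}. For one-dimensional sheaves the quivers are symmetric, so our results apply in each chart. We have not constructed a global integral Hall product there, and we do not claim a global form of Theorem \ref{ThmA}(3). The method is also blind to weights, so it says nothing about the purity conjecture of \cite{Dav19}. Finally, it is now meaningful to ask whether independence of the Euler characteristic holds for BPS cohomology over $\ZZ$. Over $\QQ$ this was conjectured for flopping curves in \cite{Dav19}, and proved for symplectic surfaces in \cite{DHKSV}.

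\end{document}
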